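\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Spiralling critical points of $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harmonic functions and planar $p$-harmonic functions are asymptotically homogeneous at their critical points. We show that this fails in high dimension. For every $p\in(1,3)$ with $p\neq2$, and all large $n$, we construct a $p$-harmonic function on $\R^n$ that rotates at a constant rate under dilations. Its blow-ups at the origin fill a circle, none of them is homogeneous, and its nodal set has no tangent cone. It follows that no scale and rotation invariant frequency can characterize homogeneous solutions.
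\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behaviour of solutions of the $p$-Laplace equation
\begin{equation}\label{plap}
\dv\big(|\nabla u|^{p-2}\nabla u\big)=0
\end{equation}
near their critical points. These are the only points at which a solution can fail to be analytic.

Our starting point is the work of Antonini, Ciraolo and Farina \cite{ACF}. For equations of $p$-Laplace type with a source $f$, they prove Sobolev estimates for the stress field and for the Hessian, and they deduce that the critical set is Lebesgue negligible when $f\ne0$ almost everywhere. When $f=0$ and $n\ge3$, little is known about the critical set. For harmonic functions its study rests on one fact: at each critical point the rescaled solutions converge to a unique homogeneous solution. It is natural to ask whether this remains true for \eqref{plap}, at least at points of finite order. We show that the answer is negative.

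Throughout the paper $1<p<3$ and $p\neq2$. A $p$-harmonic function is a weak solution of \eqref{plap} in $W^{1,p}_{loc}$, identified with its $C^1$ representative. If $u(0)=0$, a \emph{blow-up} of $u$ at the origin is a locally uniform limit of $u(r_j\,\cdot)/\sup_{B_{r_j}}|u|$ along a sequence $r_j\to0$.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $1<p<3$, $p\ne2$. There is $n_0=n_0(p)$ such that, for every $n\geq n_0$, there exist a $p$-harmonic function $u$ on $\R^n$, a $2\pi$-periodic one-parameter group of rotations $R_\theta$, and numbers $\kappa\in(3,5)$ and $\omega\neq0$, such that
\begin{equation}\label{spiral}
u(rx)=r^{\kappa}\,u(R_{\omega\log r}\,x)\qquad\text{for all }r>0,\ x\in\R^n .
\end{equation}
Moreover $u\circ R_\pi=-u$, and the functions $u\circ R_\theta$, $0\le\theta<2\pi$, are pairwise distinct.
\end{theorem}

The proof also determines the speed of rotation.

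\begin{theorem}\label{thm2}
In dimension $n=9m$, the solution in Theorem \ref{thm1} can be chosen so that, as $m\to\infty$,
\[
\kappa=4+O(m^{-1}),\qquad 
\omega=\frac{3\sqrt7}{98}\,\frac{(p-1)(p-2)}{m^2}+O(m^{-5/2}).
\]
\end{theorem}

\begin{remark}
The theorems cover the whole singular range $1<p<2$, and $p$ need not be close to $2$. The small parameter is the reciprocal of the dimension. The restriction $p<3$ comes from the method. We do not compute $n_0$, and we do not know whether spirals exist in low dimensions such as $n=3$. Our solutions vanish to finite order at the origin, so the unique continuation problem for \eqref{plap} remains open.
\end{remark}

We now describe the related literature. Sobolev regularity of the stress field was studied by Lou \cite{Lou} and by Cianchi and Maz'ya \cite{CM} before the anisotropic results of \cite{ACF}. The Hessian estimate for $p$-harmonic functions, which holds in every dimension when $1<p<3$, is due to Manfredi and Weitsman \cite{MW}. For recent progress on pointwise regularity, see \cite{BDN,LL,LO}.

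In the plane, critical points of nonconstant solutions are isolated, and the hodograph method gives an expansion whose leading term is homogeneous; see Aronsson \cite{Ar} and Iwaniec and Manfredi \cite{IM}. Zhang \cite{Zh} found a planar formula of Almgren type and discussed the obstacles to extending it. The frequency approach to unique continuation is considered in \cite{GM}. In higher dimensions, homogeneous solutions have been constructed in cones \cite{To} and in the whole space \cite{KS}. Oh \cite{Oh} proved that, for $p$ slightly larger than $2$, the rescalings at the lowest possible order converge to zero or to a unique homogeneous solution. Theorem \ref{thm1} shows that there is no such convergence theorem for critical points of arbitrary order. As far as we know, it gives the first $p$-harmonic function with a non-unique or non-homogeneous blow-up. For non-uniqueness in other problems, see \cite{AK,Wh}.

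Two ideas in the proof come from elsewhere. Lee and Oh \cite{LO} used Gaussian variables and Hermite polynomials to obtain dimension-free estimates of Cordes type for \eqref{plap} with $p$ near $2$. In equivariant dynamics it is classical that a state without reflection symmetry may drift along its group orbit \cite{Fi,Kr}. Here we build such a state from the Fano plane and add up many independent copies of it. In this regime the nonlinearity acts weakly for all $1<p<3$, and the drift can be computed.

Theorem \ref{thm1} has two consequences. The first describes the critical point.

\begin{proposition}\label{prop1}
Let $u$ be as in Theorem \ref{thm1}. Then the origin is a critical point of $u$, and $r^{-\kappa}\sup_{B_r}|u|$ is a positive constant. The blow-ups of $u$ at the origin are exactly the functions $u\circ R_\theta/\sup_{B_1}|u|$, and none of them is homogeneous. The rescaled nodal sets $r^{-1}\{u=0\}$ have no limit as $r\to0$.
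\end{proposition}

Almgren's frequency is constant exactly on homogeneous harmonic functions. The second consequence is that no quantity with the same invariances does this for \eqref{plap}.

\begin{corollary}\label{cor1}
Let $n\ge n_0(p)$. Suppose that $\mathcal F(v,r)$ is defined for all nonconstant $p$-harmonic functions $v$ on $\R^n$ and all $r>0$, and that
\[
\mathcal F\big(c\,v(\rho\,O\,\cdot),r\big)=\mathcal F(v,\rho r)\qquad\text{for all }c,\rho>0,\ O\in SO(n).
\]
Then $\mathcal F(u,\cdot)$ is constant for some $u$ that is not homogeneous.
\end{corollary}

Section \ref{s2} fixes the notation and the symmetry class. In Section \ref{s3} we construct an approximate solution and compute its speed of rotation. Section \ref{s4} contains linear estimates that are uniform in the dimension. The main results are proved in Section \ref{s5}.

\section{Notation and the Gaussian setting}\label{s2}

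We write $\e=p-2\in(-1,1)$. For matrices, $|M|$ is the Hilbert--Schmidt norm, $|M|_\op$ is the operator norm, and $B:M=\tr(B^TM)$. For $u\in W^{2,2}_{loc}$ we set
\[
B[u]=\frac{\nabla u\otimes\nabla u}{|\nabla u|^2},\qquad \fa(u)=B[u]:D^2u,
\]
with $B[u]=0$ where $\nabla u=0$. Recall that $D^2u=0$ a.e.\ on that set. We will solve \eqref{plap} in non-divergence form. This is justified by a stress field estimate of the kind proved in \cite{ACF,CM}.

\begin{lemma}\label{reg}
If $u\in W^{2,2}_{loc}(\R^n)$ and $\Delta u+\e\fa(u)=0$ a.e., then $u$ is $p$-harmonic.
\end{lemma}

\begin{proof}
Let $g=|\nabla u|$ and $M=D^2u$. Where $g>0$, put $\nu=\nabla u/g$, $a=\fa(u)$ and $b=M\nu-a\nu$. Then $|M|^2=|T|^2+2|b|^2+a^2$, where $T$ is the block of $M$ on $\nu^\perp$.

Choose smooth positive functions $k_j$, constant near $0$ and near $\infty$, with $0\le tk_j'\le k_j$ and $k_j(t)\to t$, and uniformly comparable to $\min\{\max\{t,1/j\},j\}$. Let $\beta\ge\min\{0,2\e\}$, $h=k_j^\beta$ and $\vartheta=gh'(g)/h(g)$. For smooth $u$,
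\[
\dv\big(h(g)(M\nabla u-\Delta u\,\nabla u)\big)=h(g)\big(|M|^2-(\Delta u)^2+\vartheta(|M\nu|^2-a\Delta u)\big).
\]
By approximation this holds in the sense of distributions for $u\in W^{2,2}_{loc}$. Since $\Delta u=-\e a$ and $\vartheta\ge\min\{0,2\e\}$, the right-hand side equals
\[
h(g)\big(|T|^2+(2+\vartheta)|b|^2+(1+\e)(1-\e+\vartheta)a^2\big)\ge c(p)\,h(g)|M|^2 .
\]
Hence $\int\eta^2h(g)|M|^2\le C\int h(g)g^2|\nabla\eta|^2$ for every cut-off function $\eta$. Letting $j\to\infty$, we find that $g^{\beta/2}\nabla u\in W^{1,2}_{loc}$ whenever $g\in L^{2+\beta}_{loc}$.

Iteration of the Sobolev inequality gives $g\in L^r_{loc}$ for all $r<\infty$. The choice $\beta=2\e$ then gives $g^{\e}\nabla u\in W^{1,2}_{loc}$. The divergence of this field is $g^\e(\Delta u+\e a)=0$ a.e.\ on $\{g>0\}$, and it vanishes a.e.\ on $\{g=0\}$.
\end{proof}

We denote by $\E$ the integral with respect to the standard Gaussian measure $\gamma$, by $\|\cdot\|_r$ the norm of $L^r(\gamma)$, and we write $\|\cdot\|=\|\cdot\|_2$. The operator $N=-\Delta+x\cdot\nabla$ is self-adjoint with domain $W^{2,2}(\gamma)$. Its eigenspace with eigenvalue $j$, called \emph{level $j$}, consists of the Hermite polynomials of degree $j$. We write $v_j$ for the component of $v$ in level $j$, and $v^\perp=v-v_4$. We have (see \cite{Bo})
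\[
\E(\nabla v\cdot\nabla w)=\E(v\,Nw),\qquad \|D^2v\|^2=\sum_j j(j-1)\|v_j\|^2\le\|Nv\|^2 .
\]

\subsection*{One block}
Points of $\R^9=\C\times\R^7$ are written $X=(z,y)$, and the coordinates of $y$ are indexed by $\mathbb Z/7\mathbb Z$. The sets $L_j=\{j,j+1,j+3\}$ are the lines of the Fano plane. With $\zeta=e^{2\pi i/7}$, define
\[
\phi(y)=\sum_{j=0}^6\zeta^j\,y_jy_{j+1}y_{j+3},\qquad \psi_c(X)=7^{-1/2}\re\big(cz\phi(y)\big)\quad(c\in\C),
\]
and let $\psi=\psi_1$. Each $\psi_c$ is harmonic and homogeneous of degree four. Thus $N\psi_c=4\psi_c$, and $\|\psi_c\|=|c|$. These polynomials are invariant under the finite group $\Gamma\subset O(9)$ generated by
\begin{enumerate}
\item the sign changes of the $y_i$ that preserve every monomial of $\phi$;
\item the map $(z,y)\mapsto(-z,-y)$;
\item the map $(z,(y_i))\mapsto(\zeta z,(y_{i+1}))$.
\end{enumerate}
From now on, \emph{even} and \emph{odd} refer to the map $z\mapsto-z$.

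\begin{lemma}\label{inv}
A nonzero odd $\Gamma$-invariant polynomial has degree at least four. If its degree is four, it equals some $\psi_c$.
\end{lemma}

\begin{proof}
Consider a monomial $z^a\bar z^by^\alpha$ of the polynomial. By (2), $|\alpha|$ is odd. By (1), the set $\{i:\alpha_i\text{ is odd}\}$ lies in the span of the lines over $\mathbb F_2$. The sets of odd cardinality in this span are the seven lines and the whole plane. So the degree is at least four, with equality only for $z$ or $\bar z$ times a monomial of $\phi$. Invariance under (3) determines the coefficients up to a common factor.
\end{proof}

Fix a real orthonormal basis $(h_a)$ of the $\Gamma$-invariant polynomials of mean zero, such that $Nh_a=d_ah_a$ and each $h_a$ is even or odd. By (2), all $d_a$ are even. We take $h_1=\psi_1$ and $h_2=\psi_i$. By Lemma \ref{inv}, every other odd $h_a$ has $d_a\ge6$.

\subsection*{Many blocks}
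Let $n=9m$, $x=(X_1,\dots,X_m)$ and $s=m^{-1/2}$. Let $R_\theta$ multiply each $z_j$ by $e^{i\theta}$, and write $v'=\frac{d}{d\theta}(v\circ R_\theta)|_{\theta=0}$. The same notation is used on one block. The operator $v\mapsto v'$ is skew-symmetric and commutes with $N$.

Let $\cS$ be the class of functions that are invariant under $\Gamma^m$ and under permutations of the blocks, and that satisfy $v\circ R_\pi=-v$. All these symmetries commute with $R_\theta$. For a polynomial $h$ on $\R^9$ put
\[
[h]=s\sum_{j=1}^m\big(h(X_j)-\E h\big),\qquad G_c=[\psi_c],\qquad G=G_1,\qquad Y_a=[h_a].
\]
Functions in $\cS$ have components only in the levels $4,6,8,\dots$, and level four of $\cS$ is $\{G_c:c\in\C\}$. Note that $\|G_c\|=|c|$ and $G_c'=G_{ic}$.

For $\lambda=\kappa+i\omega$ put $\Lambda v=\kappa v+\omega v'$, so that $\Lambda G_c=G_{\lambda c}$. We call $u$ a \emph{$\lambda$-spiral} if it satisfies \eqref{spiral}. In that case $x\cdot\nabla u=\Lambda u$, and therefore
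\begin{equation}\label{OU}
\Delta u=-(N-\Lambda)u .
\end{equation}

Constants $C$ may depend on $p$, but not on $m$ unless we say so. A function is $O(s^k)$ if its $L^r(\gamma)$ norm is at most $C_rs^k$ for every $r<\infty$. The moment bounds for sums of independent variables give $[h]=O(1)$. Directly from the definition,
\begin{equation}\label{rules}
\begin{aligned}
\nabla[f]\cdot\nabla[g]&=\E(\nabla f\cdot\nabla g)+s[\nabla f\cdot\nabla g],\\
|D^2[f]|^2&=\E|D^2f|^2+s[|D^2f|^2],\\
D^2[f](\nabla[g],\nabla[h])&=s\,\E\big(D^2f(\nabla g,\nabla h)\big)+s^2[D^2f(\nabla g,\nabla h)].
\end{aligned}
\end{equation}
Let $P$ be a polynomial in finitely many variables $t_a$, independent of $m$. By the chain rule and \eqref{rules}, $P(Y)$ and its first two derivatives are $O(1)$, and
\begin{equation}\label{chain}
\begin{aligned}
N\big(P(Y)\big)&=(N_0P)(Y)+O(s),\qquad N_0=\sum_ad_a(t_a\partial_a-\partial_a^2),\\
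D^2\big(P(Y)\big)(\nabla G,\nabla G)&=16\,(\partial_1^2P)(Y)+O(s).
\end{aligned}
\end{equation}
We give $t_a$ the weight $d_a$ and the parity of $h_a$. Finally, $D^2G_c$ is block diagonal with blocks $sD^2\psi_c(X_j)$, so
\begin{equation}\label{opn}
\big\||D^2G_c|_\op\big\|_r\le C_r|c|\,s^{1-2/r}.
\end{equation}

\section{The approximation argument}\label{s3}

By \eqref{OU}, a spiral solution satisfies $(N-\Lambda)u=\e\fa(u)$. In this section we solve this equation up to an error $O(s^5)$. We first need some integrals on a single block. Set
\[
\sigma=|\nabla\psi|^2,\qquad \cC=\tfrac12\nabla\psi\cdot\nabla\sigma,\qquad I=\E(\psi\psi'\sigma^2).
\]
The next lemma is the source of the rotation.

\begin{lemma}\label{fano}
$I=24\sqrt7/49$.
\end{lemma}

\begin{proof}
Let $Q=\nabla\phi\cdot\nabla\phi$, without complex conjugation. Then
\[
7\psi\psi'=-\tfrac12\im(z^2\phi^2),\qquad 
7\sigma=|\phi|^2+\tfrac12|z|^2|\nabla\phi|^2+\tfrac12\re(z^2Q).
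\]
Integrating in $z$, with $\E|z|^4=8$ and $\E|z|^6=48$, we get
\[
7^3I=-2\im\E(\phi^3\bar\phi\,\bar Q)-6D,\qquad D=\im\E\big(\phi^2|\nabla\phi|^2\bar Q\big).
\]
Since $6\bar\phi\bar Q=(9-N)\bar\phi^3$ and $N$ is self-adjoint, the first term is zero. It remains to show that $D=-28\sqrt7$.

We label the line $L_j$ by $j$ and write $y^L=\prod_{i\in L}y_i$. Expanding $\E(\phi^2|\nabla\phi|^2\bar Q)$ gives a sum over six lines $(A_1,A_2,A_3;B_1,B_2,B_3)$. Each term is the phase $\zeta^{A_1+A_2+A_3-B_1-B_2-B_3}$ times the weight
\[
\E\Big(\prod_{k=1}^3y^{A_k}y^{B_k}\sum_{i\in B_1\cap B_2}y_i^{-2}\sum_{j\in A_3\cap B_3}y_j^{-2}\Big).
\]
The weight depends only on the incidence pattern. It vanishes unless every point is covered an even number of times. So the set of lines occurring an odd number of times is either empty or one of the seven quadrilaterals, each formed by the four lines that miss a given point.

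If this set is empty, the phase is $1$ or $\zeta^{2a-2b}$ with $a\neq b$. Collineations act doubly transitively on lines, so all ordered pairs $(a,b)$ receive the same total weight. These terms have a real sum.

Now fix a quadrilateral. The phases are invariant under translation, so we may take it to be $\{0,1,2,4\}$, and multiply the result by $7$. Its labels sum to zero modulo $7$. Write it as $\{a,b,c,d\}$ in some order, and denote the point $a\cap b$ by $ab$. The collineations preserving the quadrilateral permute its four lines arbitrarily. Hence the terms with phase $\zeta^{a+b-c-d}$ again have a real sum.

The remaining terms are listed below. There $\ell\in\{3,5,6\}$ is a line outside the quadrilateral, and we name $b,c,d$ so that $\ell$ contains $ab$ and $cd$. The weights are summed over the orderings of the $A_k$ and of the $B_k$.
\[
\begin{array}{c|c|c|l}
\{A_k\}&\{B_k\}&\text{phase}&\text{total weight}\\ \hline
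\ell,\ell,a&b,c,d&\zeta^{2\ell+2a}&2\big((1+9+9)+2(1+3+3)\big)=66\\
b,c,d&\ell,\ell,a&\zeta^{-2\ell-2a}&2\big((7+15+15)+2(3+1+1)\big)=94\\
a,a,a&b,c,d&\zeta^{4a}&6\cdot9=54\\
b,c,d&a,a,a&\zeta^{-4a}&6\cdot(9+3+3)=90
\end{array}
\]
These values follow from $\E y_i^2=1$ and $\E y_i^4=3$. In the first two rows, the product of the monomials has exponent $4$ at $ab$ and $cd$, and exponent $2$ at the other points. In the first row the two inner brackets correspond to $A_3=a$ and $A_3=\ell$, with $B_3=b,c,d$ in turn. In the second row they correspond to $B_3=a$ and $B_3=\ell$, with $A_3=b,c,d$ in turn. In the last two rows the exponent is $4$ at $ab,ac,ad$ and $2$ at $bc,bd,cd$.

Let $\alpha=\zeta+\zeta^2+\zeta^4=(-1+i\sqrt7)/2$. Then
\[
\sum_{\ell,a}\zeta^{2\ell+2a}=\bar\alpha(1+\alpha)=2+\bar\alpha,\qquad \sum_a\zeta^{4a}=1+\alpha .
\]
Therefore $D=7\cdot\frac{\sqrt7}{2}\big(-(66-94)+(54-90)\big)=-28\sqrt7$.
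\end{proof}

The polynomial $\cC$ is odd and $\Gamma$-invariant. The linearization at $\psi$ of the map $f\mapsto D^2f(\nabla f,\nabla f)$ is
\[
\mathcal Lv=\tfrac12\nabla v\cdot\nabla\sigma+\nabla\psi\cdot\nabla(\nabla\psi\cdot\nabla v).
\]
We also set $w=\frac\e4(N-4)^{-1}\cC^\perp$, where the inverse is taken on the complement of level four.

\begin{lemma}\label{mom}
We have
\begin{gather}
\E(\cC\psi')=0,\qquad \E(\cC\sigma\psi')=I,\label{m1}\\
\E\big(\psi'\,\nabla\psi\cdot\nabla N^{-1}(\sigma-4)\big)=0,\label{m2}\\
\E(\psi'\mathcal Lw)=-\e I/4.\label{m3}
\end{gather}
\end{lemma}

\begin{proof}
For every polynomial $f$ we have $\E(f'f)=\E(f'Nf)=0$. Since $2\sigma=(8-N)\psi^2$ and $6\psi\sigma=(12-N)\psi^3$, this gives
\begin{equation}\label{m0}
\E(\psi\psi'\sigma)=\E(\psi^3\psi'\sigma)=0 .
\end{equation}
We will also use $\nabla\psi\cdot\nabla\psi'=\sigma'/2$ and the formula
\begin{equation}\label{ibp}
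\E(\varphi\,\nabla\psi\cdot\nabla F)=\E\big(F(4\psi\varphi-\nabla\psi\cdot\nabla\varphi)\big).
\end{equation}
Taking $\varphi=\psi'$ with $F=\sigma/2$, and then with $F=\sigma^2/4$, we obtain \eqref{m1}. Since $4\psi\psi'-\sigma'/2=\frac12N(\psi\psi')$, the left-hand side of \eqref{m2} equals $\frac12\E((\sigma-4)\psi\psi')=0$. The choice $\varphi=\psi^2\psi'$, $F=\sigma/2$ gives
\begin{equation}\label{m4}
\E(\cC\psi^2\psi')=-I-\tfrac18\E\big(\psi^2(\sigma^2)'\big)=-\tfrac34I .
\end{equation}

For polynomials $f$ and $v$, integration by parts yields
\[
\E(f\mathcal Lv)=\tfrac12\E\big(\sigma(fNv-\nabla f\cdot\nabla v)\big)
+\E\big((\nabla\psi\cdot\nabla v)(4\psi f-\nabla\psi\cdot\nabla f)\big).
\]
Exchange $f$ and $v$, subtract, and integrate by parts once more. The result is
\[
\E(f\mathcal Lv)-\E(v\mathcal Lf)=\tfrac12\E\big((\sigma+4\psi^2)(fNv-vNf)\big).
\]
Take $f=\psi'$ and $v=w$. We have $\mathcal L\psi'=\cC'$, and $\E(w\,\cC')=0$ by skew-symmetry. By \eqref{m1}, $\cC^\perp$ differs from $\cC$ by a real multiple of $\psi$, which contributes nothing by \eqref{m0}. Hence, by \eqref{m1} and \eqref{m4},
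\[
\E(\psi'\mathcal Lw)=\tfrac\e8\,\E\big((\sigma+4\psi^2)\psi'\cC\big)=\tfrac\e8(I-3I).\qedhere
\]
\end{proof}

We can now construct the approximate solution.

\begin{proposition}\label{approx}
There are a polynomial $U\in\cS$ and a number $\tilde\lambda=\tilde\kappa+i\tilde\omega$ such that
\begin{gather}
(N-\tilde\Lambda)U-\e\fa(U)=O(s^5),\label{res}\\
\tilde\kappa=4+O(s^2),\qquad\tilde\omega=\frac{\e(1+\e)}{16}\,I\,s^4+O(s^5).\label{speed}
\end{gather}
The functions $U-G$, $(U-G)'$, $\nabla(U-G)$ and $D^2(U-G)$ are $O(s^2)$. Moreover, the set
\[
\Omega=\{|\nabla U|\ge1,\ |D^2U|_\op\le s^{1/2}\}
\]
satisfies $\gamma(\R^n\setminus\Omega)\le C_ks^k$ for every $k$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the space of polynomials in the $t_a$ in which each monomial contains exactly one odd variable, to the first power. We look for
\[
U=G+s^2[w]+s^3W+s^4P(Y),\qquad \tilde\lambda=4+\kappa_2s^2+\lambda_4s^4,
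\]
with $P\in\mathcal A$ and $\lambda_4\in\C$ independent of $m$. Here $\kappa_2=-\frac\e4\E(\cC\psi)$, and
\[
W=\sum_{a\text{ odd},\ b\text{ even}}c_{ab}Y_aY_b,\qquad 
c_{ab}=-\frac{\e}{16}\,\frac{\E(\cC h_a)\,\E(\sigma h_b)}{d_a+d_b-4}.
\]
The sum is finite. For any such choice the bounds on $U-G$ hold. Since $w$ is orthogonal to level four, \eqref{rules} gives
\begin{equation}\label{den}
|\nabla U|^2=4+s[\sigma]+O(s^3).
\end{equation}
The bound on $\gamma(\R^n\setminus\Omega)$ follows from \eqref{den}, \eqref{opn} and Chebyshev's inequality with large $r$.

Next we expand $D^2U(\nabla U,\nabla U)$ by \eqref{rules}, using that odd polynomials have mean zero. The part $[\psi+s^2w]$ of $U$ contributes $s^2[\cC]+s^4[\mathcal Lw]+O(s^6)$. The terms containing $P$ are $O(s^5)$, by \eqref{chain} and $\partial_1^2P=0$. For $a$ odd and $b$ even,
\begin{multline*}
D^2(Y_aY_b)(\nabla G,\nabla G)+2D^2G\big(\nabla G,\nabla(Y_aY_b)\big)\\
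=s\big(8\delta_{1a}[\nabla\psi\cdot\nabla h_b]+\beta_bY_a\big)+O(s^2),
\end{multline*}
with constants $\beta_b$. Therefore
\[
D^2U(\nabla U,\nabla U)=s^2[\cC]+s^4[\mathcal Lw+\chi]+O(s^5),
\]
where
\[
\chi=8\,\nabla\psi\cdot\nabla\sum_bc_{1b}h_b+\sum_{a,b}c_{ab}\beta_bh_a .
\]
The function $\sum_bc_{1b}h_b$ is a multiple of $N^{-1}(\sigma-4)$, and $c_{2b}=0$ by \eqref{m1}. So \eqref{m2} gives $\E(\chi\psi')=0$.

On $\Omega$ we divide by \eqref{den}. Outside $\Omega$ we use $|\fa(U)|\le|D^2U|=O(1)$ and the smallness of the measure. This gives
\begin{equation}\label{aU}
\fa(U)=\frac{s^2}4[\cC]-\frac{s^3}{16}[\cC][\sigma]
+s^4\Big(\frac1{64}[\cC][\sigma]^2+\frac14[\mathcal Lw+\chi]\Big)+O(s^5).
\end{equation}
On the other hand, $(N-4)w-\kappa_2\psi=\frac\e4\cC$, and
\[
(N-4)W=-\frac\e{16}[\cC][\sigma]-2s\sum_{a,b}c_{ab}[\nabla h_a\cdot\nabla h_b].
\]
Thus the terms of order $s^2$ and $s^3$ in \eqref{res} cancel. By \eqref{chain}, the terms of order $s^4$ cancel if
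\[
(N_0-4)P-(\re\lambda_4)\,t_1-(\im\lambda_4)\,t_2=F,
\]
for a certain $F\in\mathcal A$ that does not depend on $P$, $\lambda_4$ or $m$. The operator $N_0-4$ multiplies a monomial of weight $d$ by $d-4$, up to terms of $\mathcal A$ of lower weight. All monomials in $\mathcal A$ other than $t_1,t_2$ have weight at least six. So the equation has a solution, and \eqref{res} follows.

To find $\tilde\omega$, multiply \eqref{res} by $G'$ and integrate. Since $U=G+O(s^2)$ and $\tilde\lambda=4+O(s^2)$, and since $[w]$ is orthogonal to level four, we get
\[
\tilde\omega=-\e\,\E\big(\fa(U)G'\big)+O(s^5).
\]
By independence of the blocks, parity and \eqref{m1},
\[
\E([\cC]G')=0,\qquad \E([\cC][\sigma]G')=sI,\qquad \E([\cC][\sigma]^2G')=O(s^2).
\]
By \eqref{m3}, $\E([\mathcal Lw+\chi]G')=-\e I/4$. Inserting these values in \eqref{aU} gives
\[
\E(\fa(U)G')=-\tfrac1{16}(1+\e)Is^4+O(s^5),
\]
which proves \eqref{speed}.
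\end{proof}

\section{Preliminary uniform bounds}\label{s4}

We now estimate the equation with frozen coefficients, uniformly in $m$. Set $B_0=\frac14\nabla G\otimes\nabla G$ and $\mathbb D=\{\lambda\in\C:|\lambda-4|\le1\}$. High levels are controlled by the Cordes condition $|\e|<1$. On the remaining levels, we use that $B_0:D^2$ almost lowers the degree.

\begin{proposition}\label{lin}
There are $\tau,C,m_0>0$, depending only on $p$, with the following property. Let $m\ge m_0$, $\lambda\in\mathbb D$ and $|\e_1|\le|\e|$. Let $B$ be a measurable symmetric matrix field with
\begin{equation}\label{adm}
B\ge0,\qquad\tr B\le1,\qquad\|B-B_0\|_4\le\tau .
\end{equation}
If $v\in\cS\cap W^{2,2}(\gamma)$, $v_4=G_c$ and $F=(N-\Lambda)v-\e_1B:D^2v$, then
\begin{equation}\label{linest}
\|Nv^\perp\|+\|F_4-G_{(4-\lambda)c}\|\le C\big(\|F^\perp\|+s^{1/2}|c|\big).
\end{equation}
\end{proposition}

\begin{proof}
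We first claim that, for each $j$ and all large $m$,
\begin{equation}\label{tri}
\|(B:D^2f)_{\ge j}\|\le C_j(s+\tau)\|f\|\qquad\text{for $f$ in level $j$ of }\cS .
\end{equation}
Here the subscript $\geq j$ denotes the projection on the levels $j,j+1,\dots$. Consider the sums
\[
e=s^l\sum h_{a_1}(X_{j_1})\cdots h_{a_l}(X_{j_l})
\]
over pairwise distinct $j_1,\dots,j_l$, where $d_{a_1}+\dots+d_{a_l}=j$ and the number of odd factors is odd. As $\{a_1,\dots,a_l\}$ ranges over multisets, they form an orthogonal basis of level $j$ of $\cS$. For large $m$, their number is independent of $m$ and their norms are at least $1/2$.

Split the product $Y_be$ according to whether the new index $j_{l+1}$ coincides with one of the old ones. By induction on $l$, this shows that $e$ is a finite sum $\sum_{k\geq0}s^kP_k(Y)$, with polynomials $P_k$ independent of $m$ and with $P_0$ of weight at most $j$. By \eqref{chain},
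\[
B_0:D^2e=4(\partial_1^2P_0)(Y)+O(s).
\]
The first term on the right is a polynomial in $x$ of degree less than $j$. Also $\|(B-B_0):D^2e\|\le\tau\|D^2e\|_4\le C_j\tau$. This proves \eqref{tri}.

Suppose now that $c=0$. Note that $|B|\le1$, so $\|B:D^2f\|\le\|Nf\|$. Also $\|(j-\Lambda)f\|\ge(j-5)\|f\|$ on level $j\ge6$, by skew-symmetry. Fix $J$ with $1-5/J>|\e|$. Projecting the equation on the levels $\ge J$ and using \eqref{tri}, we obtain
\[
(1-5/J-|\e|)\,\|Nv_{\ge J}\|\le\|F^\perp\|+C_J(s+\tau)\|v\| .
\]
For $6\le j<J$, the projection on level $j$ gives in the same way
\[
\|v_j\|\le\|F^\perp\|+\|Nv_{\geq j+1}\|+C_J(s+\tau)\|v\| .
\]
Descending from $j=J-1$ to $j=6$, we find $\|Nv\|\le C\|F^\perp\|+C(s+\tau)\|v\|$, with $C$ depending only on $p$. The last term is absorbed if $\tau$ and $s$ are small.

For general $c$, \eqref{opn} gives
\[
\|B:D^2G_c\|\le\big\||D^2G_c|_\op\big\|_4\le Cs^{1/2}|c| .
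\]
Applying the previous case to $v^\perp$ yields the bound on $\|Nv^\perp\|$. The other half of \eqref{linest} follows from $F_4-G_{(4-\lambda)c}=-\e_1(B:D^2v)_4$.
\end{proof}

We apply this estimate to spirals. Let $\Sp$ be the sphere of radius $\sqrt n$ with its uniform probability measure, and let $\varrho=|x|/\sqrt n$. A function $f$ and a matrix field $B$ on $\Sp$ are extended to $\R^n\setminus\{0\}$ by
\[
f^\lambda(x)=\varrho^\kappa f(Rx/\varrho),\qquad 
B^\lambda(x)=R^TB(Rx/\varrho)R,\qquad R=R_{\omega\log\varrho}.
\]
Then $f^\lambda$ is a $\lambda$-spiral, and $\Delta f^\lambda$ and $B^\lambda:D^2f^\lambda$ are $(\lambda-2)$-spirals. Rotation invariance gives $\|B^\lambda\|_4=\|B\|_{L^4(\Sp)}$.

For fixed $r$ and large $m$, we have $\|\varrho^\xi-1\|_r\le Cs$ uniformly for $\xi$ in a bounded subset of $\C$. Since $G_\mu$ is homogeneous and $G_\mu\circ R_\theta=G_{e^{i\theta}\mu}$, it follows that
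\begin{equation}\label{ext}
\|(G_\mu)^{\lambda-2}-G_\mu\|\le Cs|\mu|,\qquad\|B_0^\lambda-B_0\|_4\le Cs\qquad(\lambda\in\mathbb D).
\end{equation}

Let $\mathcal K$ be the set of symmetric matrix fields $B$ on $\Sp$ such that $B\ge0$, $\tr B\le1$ and $\|B-B_0\|_{L^4(\Sp)}\le\tau/2$, and such that $B(Ox)=OB(x)O^T$ for each symmetry $O$ in the definition of $\cS$, including $R_\pi$. This set is closed and convex in $L^4(\Sp)$. By \eqref{ext}, $B^\lambda$ satisfies \eqref{adm} for all $B\in\mathcal K$ when $m$ is large.

\begin{corollary}\label{frozen}
Let $m$ be large, $B\in\mathcal K$ and $\lambda\in\mathbb D$. There are a unique $\lambda$-spiral $u\in\cS\cap W^{2,2}(\gamma)$ and a unique $\mu\in\C$ such that
\begin{equation}\label{froz}
\Delta u+\e B^\lambda:D^2u=(G_\mu)^{\lambda-2},\qquad u_4=G .
\end{equation}
They satisfy
\begin{equation}\label{small}
\|N(u-G)\|+|\lambda-\mu-4|\le Cs^{1/2}.
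\end{equation}
\end{corollary}

\begin{proof}
For $f\in\cS\cap W^{2,2}(\Sp)$, $\mu\in\C$ and $|\e_1|\le|\e|$, put $u=f^\lambda$ and
\[
\Phi=\Delta u+\e_1B^\lambda:D^2u-(G_\mu)^{\lambda-2},\qquad u_4=G_c .
\]
The map $T_{\e_1}(f,\mu)=(\Phi|_\Sp,c)$ is a bounded real linear operator from $(\cS\cap W^{2,2}(\Sp))\times\C$ to $(\cS\cap L^2(\Sp))\times\C$.

By \eqref{OU}, Proposition \ref{lin} applies with $F=-\Phi-(G_\mu)^{\lambda-2}$. Together with \eqref{ext}, it gives
\[
\|Nu^\perp\|+|\mu-(\lambda-4)c|\le C\big(\|\Phi\|+s|\mu|+s^{1/2}|c|\big).
\]
For large $m$ we can absorb the term $s|\mu|$, and we obtain
\begin{equation}\label{apr}
\|Nu^\perp\|+|\mu-(\lambda-4)c|\le C\big(\|\Phi\|+s^{1/2}|c|\big).
\end{equation}
For fixed $m$, the Gaussian norms of spirals are equivalent to the corresponding norms on $\Sp$. So $T_{\e_1}$ is bounded below, uniformly in $\e_1$.

The operator $f\mapsto\Delta f^\lambda|_\Sp$ has principal part $\Delta_\Sp f+n^{-1}\omega^2f''$. It is therefore homotopic to $\Delta_\Sp$ through elliptic operators that commute with the symmetries of $\cS$. Hence $T_0$ is Fredholm of index zero, and so it is invertible. By the method of continuity, $T_\e$ is invertible. Finally, \eqref{small} is \eqref{apr} with $\Phi=0$ and $c=1$.
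\end{proof}

\section{Proof of the main results}\label{s5}

We first obtain an exact spiral solution by a fixed point argument, and then compare it with the function $U$ of Proposition \ref{approx}.

\begin{proof}[Proof of Theorem \ref{thm2}]
\emph{Step 1: a regularized problem.}
For $0<\eta\le s$ and $u\in W^{2,2}(\gamma)$, let
\[
B_\eta[u]=\frac{\nabla u\otimes\nabla u}{|\nabla u|^2+\eta^2\varrho^{2\kappa-2}} .
\]
If $u$ is a $\lambda$-spiral, this field is the extension $(B_\eta[u]|_\Sp)^\lambda$ of its restriction to $\Sp$.

Recall that $|\nabla G|^2=4+O(s)$. Hence, if $\|\nabla(u-G)\|\le Cs^{1/2}$, both $B_\eta[u]-B_0$ and $B[u]-B_0$ tend to zero in measure as $m\to\infty$. They are also $O(1)$. Therefore
\begin{equation}\label{close}
\|B_\eta[u]-B_0\|_4+\|B[u]-B_0\|_4\longrightarrow0,
\end{equation}
uniformly in such $u$, in $\eta$ and in $\lambda\in\mathbb D$. In particular, by \eqref{ext}, $B_\eta[G]|_\Sp\in\mathcal K$ for large $m$, so $\mathcal K$ is not empty.

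Given $(B,\lambda)\in\mathcal K\times\mathbb D$, let $(u,\mu)$ solve \eqref{froz}, and set
\[
\Psi(B,\lambda)=\big(B_\eta[u]|_\Sp,\ \lambda-\mu\big).
\]
By \eqref{small}, \eqref{close} and \eqref{ext}, $\Psi$ maps $\mathcal K\times\mathbb D$ into itself for all large $m$, independently of $\eta$.

Fix such an $m$. The restrictions $u|_\Sp$ are bounded in $W^{2,2}(\Sp)$, so the fields $\nabla u|_\Sp$ lie in a compact subset of $L^2(\Sp)$. Since $B_\eta[u]|_\Sp$ is a bounded Lipschitz function of $\nabla u$, the image of $\Psi$ is precompact.

The map $\Psi$ is also continuous. Indeed, let $(B_k,\lambda_k)\to(B,\lambda)$. The fields $B_k$ are uniformly bounded and converge in measure. So every weak limit of the solutions $(u_k|_\Sp,\mu_k)$ solves the limit problem, and the solution of that problem is unique.

By Schauder's theorem, $\Psi$ has a fixed point, at which $\mu=0$. We thus obtain a $\lambda_\eta$-spiral $u_\eta\in\cS$ with
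\[
\Delta u_\eta+\e B_\eta[u_\eta]:D^2u_\eta=0,\qquad (u_\eta)_4=G,\qquad \|N(u_\eta-G)\|+|\lambda_\eta-4|\le Cs^{1/2}.
\]

\emph{Step 2: passage to the limit.}
Keep $m$ fixed and let $\eta\to0$ along a subsequence. We may assume that $\lambda_\eta\to\lambda$, that $u_\eta\rightharpoonup u$ in $W^{2,2}(\gamma)$, and that $\nabla u_\eta\to\nabla u$ a.e. Then $u\in\cS$ is a $\lambda$-spiral with
\[
u_4=G,\qquad\|N(u-G)\|+|\lambda-4|\le Cs^{1/2}.
\]
On $\{\nabla u\ne0\}$ we have $B_\eta[u_\eta]\to B[u]$ a.e., so $\Delta u+\e\fa(u)=0$ a.e.\ on this set. On its complement, $D^2u=0$ a.e. By Lemma \ref{reg}, $u$ is $p$-harmonic in $\R^n$.

\emph{Step 3: the speed of rotation.}
We have $U_4=G_c$ with $c=1+O(s^2)$. Replace $u$ by $|c|\,u\circ R_{\arg c}$. This is again a $p$-harmonic $\lambda$-spiral in $\cS$, and it still satisfies $\|\nabla(u-G)\|\le Cs^{1/2}$. Now $v=u-U$ has $v_4=0$, and $B=B[u]$ satisfies \eqref{adm} by \eqref{close}.

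Subtracting \eqref{res} from $(N-\Lambda)u=\e B:D^2u$, we get
\[
(N-\Lambda)v-\e B:D^2v=G_{\lambda-\tilde\lambda}+\mathcal E,
\]
where
\[
\mathcal E=(\Lambda-\tilde\Lambda)(U-G)+\e\big(B[u]-B[U]\big):D^2U+O(s^5).
\]
On $\Omega$ we have
\[
\big|(B[u]-B[U]):D^2U\big|\le4\,\frac{|\nabla v|}{|\nabla U|}\,|D^2U|_\op\le4s^{1/2}|\nabla v| .
\]
Outside $\Omega$ this term is at most $2|D^2U|$, so its contribution is $O(s^5)$. Consequently
\[
\|\mathcal E\|\le C\big(s^2|\lambda-\tilde\lambda|+s^{1/2}\|Nv\|+s^5\big).
\]
Proposition \ref{lin} gives $\|Nv\|+|\lambda-\tilde\lambda|\le C\|\mathcal E\|$. For large $m$ we conclude that $|\lambda-\tilde\lambda|\le Cs^5$. By \eqref{speed} and Lemma \ref{fano},
\[
\kappa=4+O(m^{-1}),\qquad\omega=\frac{3\sqrt7}{98}\,\frac{\e(1+\e)}{m^2}+O(m^{-5/2}).
\]
In particular, $\omega\ne0$ for large $m$. Since $u\in\cS$, we have $u\circ R_\pi=-u$. The functions $u\circ R_\theta$, $0\le\theta<2\pi$, are distinct because their components in level four are $G_{ce^{i\theta}}$.
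\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Fix $m$ so large that the construction above gives $\kappa\in(3,5)$ and $\omega\neq0$, and put $n_0=9m$. For $n>n_0$, extend $u$ to be independent of the additional variables, and let $R_\theta$ fix them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
By \eqref{spiral}, $\sup_{B_r}|u|=r^\kappa\sup_{B_1}|u|$. As $\kappa>1$, the origin is a critical point. Moreover,
\[
\frac{u(r\,\cdot)}{\sup_{B_r}|u|}=\frac{u\circ R_{\omega\log r}}{\sup_{B_1}|u|}.
\]
Since $\omega\ne0$, this identifies the blow-ups. If one of them were homogeneous, then $u$ would be homogeneous, necessarily of degree $\kappa$. Then \eqref{spiral} would give $u\circ R_\theta=u$ for all $\theta$, which is false.

Let $Z=\{u=0\}$. The sets $r^{-1}Z=R_{-\omega\log r}Z$ are periodic in $\log r$, so they can converge only if $Z$ is invariant under every $R_\theta$. But if $x\notin Z$, then $u(R_\pi x)=-u(x)$, and so the orbit of $x$ meets $Z$. Hence $Z$ is not invariant.
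\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For the solution of Theorem \ref{thm1},
\[
\mathcal F(u,r)=\mathcal F(u(r\,\cdot),1)=\mathcal F(r^\kappa u\circ R_{\omega\log r},1)=\mathcal F(u,1)\qquad\text{for all }r>0 .
\]
By Proposition \ref{prop1}, $u$ is not homogeneous.
\end{proof}

\end{document}
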